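\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\G}{{\rm G}}
\newcommand{\K}{{\rm K}}
\newcommand{\U}{{\rm U}}
\newcommand{\Ce}{{\rm C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Pp}{{\mathcal P}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\id}{{\rm id}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\rank}{{\rm rank}\,}
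\newcommand{\CF}{{\rm CF}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\begin{document}

\title{Relative periodic orbits and\\ the Arnold conjecture for symplectic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an invariant Hamiltonian system has a contractible relative
periodic orbit on each nonempty compact level of the moment map, as conjectured by
Cieliebak, Gaio, Mundet i Riera, and Salamon. On a regular level we show that a
nondegenerate system has at least as many relative periodic orbits as the rank of
the Chen--Ruan cohomology of the quotient. This is the rational Arnold conjecture
for all closed symplectic orbifolds. Examples show that the bound is sharp, and
that the number of fixed points in the quotient can be smaller than the sum of its
Betti numbers by an arbitrarily large factor.
\end{abstract}

\tableofcontents

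\section{Introduction}

This paper is about periodic orbits of Hamiltonian systems with symmetry.
Let a compact Lie group $\G$ act on a symplectic manifold $(M,\om)$ with an
equivariant moment map $\mu:M\to\g$, where $\g$ is identified with its dual by an
invariant inner product. Let $H_t=H_{t+1}:M\to\R$ be a smooth invariant
Hamiltonian and define $X_{H_t}$ by $\iota(X_{H_t})\om=dH_t$.
Following~\cite{CGMS}, up to the sign of $H$, we call a solution
$x_0:\R\to M$, $g_0\in\G$ of
\begin{equation}\label{eq:per}
     \dot x_0(t)=X_{H_t}(x_0(t)),\qquad x_0(t+1)=g_0x_0(t)
\end{equation}
a {\bf relative periodic orbit}. The pairs $(x_0,g_0)$ and $(gx_0,gg_0g^{-1})$
are {\bf equivalent} for $g\in\G$. The orbit is {\bf contractible} if
$t\mapsto g(t)^{-1}x_0(t)$ is a contractible loop in $M$ for some smooth
$g:\R\to\G$ with $g(t+1)=g_0g(t)$.

Cieliebak, Gaio, Mundet i Riera, and Salamon~\cite[Theorem~A]{CGMS} found one
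contractible relative periodic orbit in $\mu^{-1}(\tau)\ne\emptyset$ when $\mu$ is
proper, $M$ is convex at infinity and symplectically aspherical, and $\tau$ is a
central regular value. They conjectured that only properness is
needed~\cite[Conjecture~8.7]{CGMS}. Our first theorem proves this.

\medskip\noindent{\bf Theorem~A.}
{\it Let $\tau\in\g$ and suppose that $\mu^{-1}(\tau)$ is compact and nonempty.
Then~(\ref{eq:per}) has a contractible solution in $\mu^{-1}(\tau)$.
If $\tau$ is a singular value of $\mu$ it has infinitely many inequivalent ones.}

\medskip\noindent
The proof is short. It applies the Arnold conjecture for manifolds to a closed
stratum of the quotient. The number one cannot be raised in this generality,
even for the trivial group: Jiao and Yuan~\cite{JY} have constructed Hamiltonian
diffeomorphisms of closed manifolds of dimension at least six with a single
fixed point.

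Our main result gives the sharp bound in the nondegenerate case.
Let $\tau$ be a regular value, with stabilizer $\G_\tau$. The symplectic quotient
and its {\bf inertia space} are
$$
     \bar M:=\mu^{-1}(\tau)/\G_\tau,\qquad
     I\bar M:=\{(x,g)\in\mu^{-1}(\tau)\times\G_\tau\,|\,gx=x\}/\G_\tau.
$$
The space $I\bar M$ contains $\bar M$ as an open and closed subset, and its
cohomology is, up to grading, the Chen--Ruan cohomology of $\bar M$~\cite{CR}.
Let $\phi$ be the time-one map of $H$. A solution of~(\ref{eq:per}) in
$\mu^{-1}(\tau)$ is {\bf nondegenerate} if $1$ is not an eigenvalue of the map
induced by $g_0^{-1}\phi$ on $T_x\mu^{-1}(\tau)/\g_\tau x$, where $x=x_0(0)$.

\medskip\noindent{\bf Theorem~B.}
{\it Let $\tau\in\g$ be a regular value such that $\mu^{-1}(\tau)$ is compact and
all relative periodic orbits in $\mu^{-1}(\tau)$ are nondegenerate. Then there
are at least
$$
     \dim H^*(I\bar M;\Q)
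$$
inequivalent relative periodic orbits in $\mu^{-1}(\tau)$ whose projections are
contractible loops in the topological space $\bar M$.}

\medskip\noindent
We prove this for every closed symplectic orbifold (Theorem~\ref{thm:main}).
When $\G_\tau$ acts freely it is the theorem of Fukaya--Ono~\cite{FO} and
Liu--Tian~\cite{LT}, which is now known over the integers~\cite{BX}.
Floer theories based on the vortex equations were proposed in~\cite{CGS} and
developed, for free actions on the level set, in~\cite{FR,XU}. In the presence of
isotropy the closest earlier result is that of Mak, Seyfaddini, and
Smith~\cite{MSS}. They construct orbifold Floer cohomology for the quotient of a
closed manifold with rational symplectic class by a {\it finite} group, and
identify it with Chen--Ruan cohomology. This gives the lower bound for those
orbifolds. Floer theory on more general orbifolds is outlined by Chen, Ono, and
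Wang~\cite{COW}. Theorem~B is the inequality one expects from such a theory, but
we know of no earlier proof of it in general.

Our proof uses no holomorphic curves in orbifolds. We embed the level set in a
closed manifold $Y$ with a torus action and study the Hamiltonians
$\frac c2|\mu|^2$ and $\frac c2|\mu|^2+H$ on a finite dimensional approximation
of the Borel construction of $Y$. Near the level set, and in low degrees, the
first has many copies of $H^*(I\bar M)$ among its Floer generators, and the second
has at most about the same number of copies of the set of relative periodic orbits.
Two a priori estimates separate these generators from the others, and the
inequality appears as $c\to\infty$. The idea of recovering the cohomology of a
quotient from the equivariant Floer theory of $\frac c2|\mu|^2$ is due to Pomerleano
and Teleman~\cite{PT}, who treat the monotone case. Floer theory on approximations
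of the Borel construction goes back to Givental and Kim~\cite{GK}. We use as black
boxes the Morse--Bott Floer theory of closed manifolds~\cite{FOOO1,FOOO2}, the
resolutions of Niederkr\"uger and Pasquotto~\cite{NP}, and Kirwan's
theorems~\cite{KIRWAN}.

A fixed point of $\phi$ in $\bar M$ with isotropy group $\Gamma$ accounts for at
most $|\Gamma|$ classes of relative periodic orbits. So if all isotropy groups have
order at most $k$, Theorem~B gives
\begin{equation}\label{eq:fix}
     \#{\rm Fix}(\phi:\bar M\to\bar M)\ge\frac1k\dim H^*(I\bar M;\Q).
\end{equation}
Morse theory suggests the lower bound $\dim H^*(\bar M;\Q)$ for the left hand
side. This is false, even under the hypotheses of~\cite{CGMS}.

\medskip\noindent{\bf Theorem~C.}
{\it Let $k\ge2$, let $S^1$ act on $M=\C^{k+1}\times\T^2$ with weights
$(k,1,\dots,1)$ on the first factor, and fix a nonempty regular level. Then
$$
     \dim H^*(\bar M;\Q)=4k+4,\qquad \dim H^*(I\bar M;\Q)=8k.
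$$
There is an invariant Hamiltonian with exactly $8$ fixed points in $\bar M$ and
exactly $8k$ classes of relative periodic orbits on this level, all nondegenerate.}

\medskip\noindent
In these examples equality holds in Theorem~B and in~(\ref{eq:fix}).

Theorem~A is proved in Section~\ref{sec:exist}. In Section~\ref{sec:model} we
construct the manifold $Y$. Section~\ref{sec:floer} states what we need from Floer
theory. Sections~\ref{sec:arnold} and~\ref{sec:example} contain the proofs of
Theorems~B and~C. Two lemmas, on flat connections and on a linearized operator, are
deferred to the appendices.


\section{Existence on every level}\label{sec:exist}

The manifold $Z/\bar\Ce$ below is a finite cover of a union of closed strata of the
quotient in the sense of Sjamaar and Lerman~\cite{SL}.

\begin{proof}[Proof of Theorem~A]
The compact set $\mu^{-1}(\tau)$ meets finitely many orbit types. Among the
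stabilizers of its points choose one, $\K\subset\G_\tau$, of largest dimension and,
subject to this, with the largest number of components. Then every point of
$$
     Z:=\mu^{-1}(\tau)\cap M^\K
$$
has stabilizer $\K$. By the slice theorem so does every nearby point $x\in M^\K$.
At such a point the image of $d\mu(x)$ is $\fk^\perp$, and hence
$d\mu(x)T_xM^\K=(\fk^\perp)^\K$. So $\mu|_{M^\K}$ has constant rank near $Z$, and
$Z$ is a finite union of closed manifolds with $T_xZ=(\ker d\mu(x))^\K$.
The kernel of $\om$ on $\ker d\mu(x)$ is $\g_\tau x$. Averaging over $\K$ shows that
its kernel on $T_xZ$ is $(\g_\tau)^\K x$.

Let $\Ce$ be the identity component of the centralizer of $\K$ in $\G_\tau$. Its Lie
algebra is $(\g_\tau)^\K$, and $\bar\Ce:=\Ce/(\Ce\cap\K)$ acts freely on $Z$. Hence
each component of $Z/\bar\Ce$ is a closed symplectic manifold. The flow of $H$
preserves $Z$ and descends to a Hamiltonian flow on $Z/\bar\Ce$. This flow has a
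contractible $1$-periodic orbit $\bar x$, by~\cite{FO,LT} and approximation by
nondegenerate Hamiltonians. Lifting a disc that bounds $\bar x$ we obtain a
contractible loop $x$ in $Z$ over $\bar x$.

The trajectory $x_0$ of $H$ through $x(0)$ has the form $x_0(t)=\bar g(t)x(t)$ with
$\bar g(t)\in\bar\Ce$ and $\bar g(0)=1$. Since $H$ is invariant and periodic,
$x_0(t+1)=\bar g(1)x_0(t)$. Thus $\bar g(t+1)=\bar g(1)\bar g(t)$, and
$\bar g^{-1}\p_t\bar g$ is periodic. Lift it to a periodic path $\xi$ in the Lie
algebra of $\Ce$ and solve $g^{-1}\p_tg=\xi$, $g(0)=1$. Then $g$ lifts $\bar g$,
$g(t+1)=g_0g(t)$ for $g_0:=g(1)$, and $g^{-1}x_0=x$. So $(x_0,g_0)$ is a
contractible solution of~(\ref{eq:per}).

If $\tau$ is singular there is a nonzero $\eta\in\fk$. For every $s\in\R$ the pair
$(x_0,g_0\exp(s\eta))$ solves~(\ref{eq:per}), and the path $g(t)\exp(ts\eta)$ shows
that it is contractible. Since $g_0$ commutes with $\exp(s\eta)$, the spectrum of
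$g_0\exp(s\eta)$ in a faithful representation takes infinitely many values.
Hence infinitely many of these pairs are inequivalent.
\end{proof}


\section{Presymplectic manifolds}\label{sec:model}

\subsection{The inequality for orbifolds}

A {\bf presymplectic $\G$-manifold} is a closed manifold $Z$ with a locally free
$\G$-action and a closed invariant $2$-form $\om$ whose kernel at $z$ is $\g z$. Put
$$
     \pi:Z\to X:=Z/\G,\qquad IX:=\{(z,g)\,|\,gz=z\}/\G.
$$
Every closed symplectic orbifold arises in this way. For effective orbifolds take
the frame bundle, and for the general case see~\cite{PARDON}.

Given invariant functions $H_t=H_{t+1}$ on $Z$, choose invariant vector fields
$V_t=V_{t+1}$ with $\iota(V_t)\om=dH_t$ and let $\phi$ be their time-one map. Define
$$
     \Pp(H):=\{(z,g)\in Z\times\G\,|\,\phi(z)=gz\}/\G.
$$
Each element determines a loop in $X$. Let $\Pp_0(H)\subset\Pp(H)$ be the subset for
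which this loop is contractible. Call $H$ {\bf nondegenerate} if, for each
$[z,g]\in\Pp(H)$, the map induced by $g^{-1}\phi$ on $T_zZ/\g z$ does not have the
eigenvalue $1$. Then $\Pp(H)$ is compact and discrete, hence finite. Another choice of
$V_t$ replaces $\phi(z)$ by $\gamma(z)\phi(z)$, where $\gamma:Z\to\G$ is equivariant
for conjugation. The bijection $(z,g)\mapsto(z,\gamma(z)g)$ shows that these notions
do not depend on $V_t$.

\begin{theorem}\label{thm:main}
Every nondegenerate Hamiltonian on a presymplectic $\G$-manifold satisfies
$\#\Pp_0(H)\ge\dim H^*(IX;\Q)$.
\end{theorem}

Theorem~B is the case of the $\G_\tau$-manifold $\mu^{-1}(\tau)$.
Neither side of the inequality changes if we embed $\G$ in $\U(r)$ and replace $Z$ by
$\U(r)\times_\G Z$. Both sides are then additive over the components of $Z$. So until
the end of Section~\ref{sec:arnold} we assume that $\G=\U(r)$ with $r\ge1$, that $Z$ is
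connected, and that $H$ is nondegenerate. We denote by $T\subset\G$ the diagonal torus
and by $\ft$ its Lie algebra. Cohomology has real coefficients.

\subsection{A closed Hamiltonian torus manifold}

Let $\Theta\subset X$ be the union of the finitely many loops determined by $\Pp(H)$.
It has Hausdorff dimension, and hence covering dimension, at most one
(see~\cite[Chapter~VII]{HW}). By Lemma~\ref{le:flat} there is a connection
$\alpha\in\Om^1(Z,\g)$ which is flat over an open neighbourhood $O$ of $\Theta$. Thus
\begin{equation}\label{eq:flat}
     \iota(v)d\alpha=0\quad\mbox{for all $v\in\ker\alpha$ over $O$.}
\end{equation}
From now on we choose $V_t\in\ker\alpha$, and $\mu$ denotes the moment map in the
next proposition.

\begin{proposition}\label{prop:model}
After shrinking $O$, there are a closed connected Hamiltonian $T$-manifold
$(Y,\Om,\mu)$ and a constant $\eps>0$ with the following properties.
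\begin{description}
\item[(i)] The set $U:=\{|\mu|<5\eps\}$ is equivariantly identified with
$Z\times\{m\in\ft\,|\,|m|<5\eps\}$, and $\mu(z,m)=m$. The map $(z,m)\mapsto\pi(z)$
extends to a $T$-invariant continuous map $Y\to X$.
\item[(ii)] The Hamiltonian vector field $X_{H_t}$ of the pullback of $H_t$ to $U$
lies in $\ker\alpha\cap\ker d\mu$ and equals $V_t$ over $O$. Every trajectory $y$ of it
with $y(1)\in Ty(0)$ lies over $\Theta$.
\item[(iii)] The class $c_1^T(TY)$ is represented by a closed invariant $2$-form
$\rho$ and a map $\nu:Y\to\ft$ with $\iota(X_\xi)\rho=d\inner{\nu}{\xi}$, such that
on $\{|\mu|\le4\eps\}$ we have $\nu=0$ and, over $O$, $\iota(X_{H_t})\rho=0$.
\end{description}
\end{proposition}

We use the following result of Niederkr\"uger and Pasquotto
(\cite[Theorem~1]{NP}, in the equivariant form given in Section~4 of that paper).
Let $P$ be a presymplectic $T'$-manifold, where the torus $T'$ acts freely on a dense
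set, and let a second torus $T$ act on $P$, commuting with $T'$ and with a moment map.
Then there are a closed Hamiltonian $T$-manifold $Y$ and a continuous equivariant map
$Y\to P/T'$ which is an isomorphism of Hamiltonian $T$-manifolds over the complement
of any prescribed invariant neighbourhood of the singular set.

\begin{proof}[Proof of Proposition~\ref{prop:model}]
For small $\eta\in\ft$ the form $\om_\eta:=\om-\inner{\eta}{d\alpha}$ is nondegenerate
on $\ker\alpha$. Let $V^\eta_t\in\ker\alpha$ be dual to $dH_t$ with respect to
$\om_\eta$. By compactness, if $\eta$ is small enough, every trajectory of $V_t^\eta$
with $z(1)\in\G z(0)$ lies over $O$. There $V_t^\eta=V_t$ by~(\ref{eq:flat}), so the
trajectory lies over $\Theta$. Fix $m_0\in\ft$ with distinct eigenvalues such that this
holds for all $\eta$ near $m_0$. The subspaces $\ker\alpha$ and $\g z$ are
$\om_\eta$-orthogonal, and on $\g z$ the form is $\pm\inner{\eta}{[\cdot,\cdot]}$.
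So $\om_\eta$ has kernel $\ft z$ for $\eta$ near $m_0$.

Let $T$ act by rotations on a product $S=(S^2)^r$ of small spheres, with symplectic
form $\om_S$ and moment map $m$ onto a cube centred at zero. Then
$$
     P:=Z\times S,\qquad \om-d\inner{m_0+m}{\alpha}+\om_S
$$
is presymplectic for the antidiagonal torus $T'$. The action of $T$ on the first factor
has moment map $m$. Over the open cube $T'$ acts freely, and the quotient is the product
of $Z$ with the open cube, with the form $\om-d\inner{m_0+m}{\alpha}$. Choose $\eps$ so
that the closed ball of radius $5\eps$ lies in the open cube, and resolve $P/T'$ away
from this ball. Let $Y$ be the component that contains $Z\times\{0\}$. The fibres of
$\mu$ are connected~\cite{ATIYAH}, so $\mu^{-1}(m)=Z\times\{m\}$ for $|m|<5\eps$.
The composition $Y\to P/T'\to X$ gives~(i). On $Z\times\{m\}$ we have
$X_{H_t}=V_t^{m_0+m}$. This gives~(ii), which remains true when $O$ shrinks.

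By the Leray--Hirsch theorem, $H^2_T(U)=H^2_T(Z)$ is spanned by the image of
$H^2_\G(Z)=H^2(X)$ and the classes of the $T$-basic forms $\inner{\xi}{d\alpha}$,
$\xi\in\ft$. Since the \v Cech group $\check H^2(\Theta)$ vanishes, each class in
$H^2(X)$ vanishes on a neighbourhood of $\Theta$, and so is represented by a $\G$-basic
form that is zero near $\Theta$. Hence, by~(\ref{eq:flat}) and after shrinking $O$,
the class $c_1^T(TY)|_U$ is represented by a $T$-basic form $\rho_1$ with
$\iota(X_{H_t})\rho_1=0$ over $O$. Any global representative in the Cartan model differs
from $(\rho_1,0)$ on $U$ by the equivariant differential of an invariant $1$-form.
Cutting off this $1$-form outside $\{|\mu|\le4\eps\}$ proves~(iii).
\end{proof}


\section{Morse--Bott Floer complexes}\label{sec:floer}

This section states the results of Fukaya, Oh, Ohta, and Ono in the form we need.
Let $(W,\Om_W)$ be a closed symplectic manifold with a compatible almost complex
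structure $J$. A Hamiltonian $K$ on $W$ is {\bf Morse--Bott} if the fixed points of its
time-one map $\phi_K$ form a submanifold with tangent spaces $\ker(d\phi_K-\id)$.
A {\bf component} of $K$ is a connected component $P$ of the set of contractible
$1$-periodic orbits.

An orbit $x\in P$ with a capping disc $v$ determines a Cauchy--Riemann operator on the
capped half cylinder, modelled at infinity on the linearized flow
(see~\cite[Section~2]{FOOO1}). Its determinant defines a local system $o_P$ of rank one.
If the linearized flow is complex linear the operators can be taken complex linear, and
so $o_P$ is trivial. The index $\ind(x,v)$ of the operator is locally constant and does
not change when a summand with trivial flow is added. It satisfies
$\ind(x,v\#A)=\ind(x,v)+2c_1(A)$ for $A\in\pi_2(W)$.

Fix a smooth nondecreasing function $\beta$ with $\beta(s)=0$ for $s\le-1$ and
$\beta(s)=1$ for $s\ge1$. For Morse--Bott Hamiltonians $K_-\le K_+$ put
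$K_s:=K_-+\beta(s)(K_+-K_-)$ and consider solutions $u:\R\times\R/\Z\to W$ of
\begin{equation}\label{eq:floer}
     \p_su+J\bigl(\p_tu-X_{K_s}(u)\bigr)=0
\end{equation}
that converge to contractible orbits $x_\pm$ of $K_\pm$. The {\bf weight} of $u$ is
\begin{equation}\label{eq:weight}
     \int u^*\Om_W+\int_0^1\bigl(K_+(x_+)-K_-(x_-)\bigr)dt
     =\iint\Bigl(|\p_su|^2+(\p_sK_s)(u)\Bigr)ds\,dt.
\end{equation}
A {\bf chain for $K$} is a finite sequence of solutions with $K_-=K_+=K$, possibly with
trees of $J$-holomorphic spheres attached, in which each solution starts in the
component where the previous one ends. A {\bf chain for $(K_-,K_+)$} consists in the same
way of solutions for $K_-$, one solution of~(\ref{eq:floer}), and solutions for $K_+$.
The weight of a chain is the sum of the weights of its cylinders and the areas of its
spheres. It is an upper bound for the total energy.

Let $\Lambda_0$ be the Novikov ring of series $\sum a_jq^{\lambda_j}$ with $a_j\in\R$ and
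$0\le\lambda_j\to\infty$. Fix $E>0$, let $\Lambda:=\Lambda_0/q^E\Lambda_0$ with maximal
ideal $\fm$, and put
$$
     \CF(K):=\bigoplus_PH^*(P;o_P)\otimes\Lambda.
$$

\begin{theorem}[\cite{FOOO1,FOOO2}]\label{thm:floer}
Given finitely many Morse--Bott Hamiltonians, there are $\Lambda$-linear differentials $d$
on $\CF(K)$, unchanged when a constant is added to $K$, and continuation cochain maps
$\CF(K_-)\to\CF(K_+)$ for $K_-\le K_+$, with the following properties.
\begin{description}
\item[(Support)] If $d$, respectively a continuation map, has a nonzero entry from
$H^j(P;o_P)$ to $H^{j'}(P';o_{P'})$, then there is a chain from some $x\in P$ to some
$x'\in P'$, of weight less than $E$, such that
$$
     j'+\ind(x',v')-j-\ind(x,v)=1,\mbox{ respectively }0.
$$
Here $v'$ is obtained from $v$ by attaching the chain, joined up by paths in the
intermediate components.
\item[(Composition)] If $K\le K'\le K+h$ for a constant $h$, then the composition
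$\CF(K)\to\CF(K')\to\CF(K+h)=\CF(K)$ induces multiplication by $q^h$ on cohomology.
\item[(Leading term)] Let $Q$ be the union of the components of $K_-$. Suppose that the
solutions of~(\ref{eq:floer}) of weight zero, which are independent of $s$, form a union
$P\subset Q$ of components of $K_+$. Suppose also that their linearized operators, with the
limits free to move in $Q$ and $P$, are onto. Then $o_Q|_P\cong o_P$, and modulo $\fm$ the
continuation map is the restriction $H^*(Q;o_Q)\to H^*(P;o_P)$.
\item[(Rank)] If $\sum_P\dim H^*(P;o_P)=\dim H^*(W)$ then $d=0$.
\end{description}
\end{theorem}

\begin{remark}\rm
Here is how to read this from the sources. The Kuranishi structures for the differential,
the continuation maps, and their compositions and homotopies are constructed
in~\cite{FOOO1}. In~\cite[Chapters~16 and~19]{FOOO2} they are turned, below any energy level
$E$, into operators on $\bigoplus_P\Om^*(P;o_P)\otimes\Lambda$. Apart from the de Rham
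differential, each term is pullback followed by pushforward along a compactified moduli
space, multiplied by $q$ to the power~(\ref{eq:weight}). We pass to harmonic forms by the
homological perturbation lemma~\cite{GUG}. The new operators are finite sums of products of
these terms with operators on the individual components, which gives {\it (Support)}.
The homotopies in {\it (Composition)} can be taken nondecreasing in $s$, so no negative
powers of $q$ occur. In {\it (Leading term)} the moduli space of weight zero is the closed,
transversally cut out manifold $P$, and its evaluation maps are the inclusion and the
identity. Finally, $\CF(K)$ is homotopy equivalent to the reduction of a complex over
$\Lambda_0$ with the same generators, whose cohomology over the Novikov field is that of
$W$~\cite[Theorem~1.3]{FOOO1}. Under the hypothesis of {\it (Rank)} the differential of the
latter vanishes. Since $d\equiv0$ modulo $\fm$, the equivalence is an isomorphism, and $d=0$.
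\end{remark}


\section{The Arnold inequality}\label{sec:arnold}

\subsection{The setup}

Fix $Y$ as in Proposition~\ref{prop:model} and an invariant compatible almost complex
structure on it. Multiply $H$ by a cutoff function of $|\mu|$ that equals one for
$|\mu|\le4\eps$ and is supported in $U$. We denote the resulting Hamiltonian on $Y$ again by
$H$, and put
$$
     h:=\max|H|+2,\qquad E:=2h+1.
$$
There are two large parameters, a real number $c\ge\eps^{-2}$ and an integer $N\ge\dim Y$.
We shall choose $c$ first and $N$ afterwards.

Let $\theta$ be the standard connection on the $T$-bundle
$\bS:=(S^{2N+1})^r\to\bP:=(\C P^N)^r$. For a $T$-space $A$ write $A_N:=(A\times\bS)/T$.
Since $\bS$ is $2N$-connected, $H^j(A_N)=H^j_T(A)$ for $j\le2N$. Put $W:=Y_N$.
The connection splits the tangent spaces of $W$ as $TY\oplus T\bP$. For large $a$ the form
$$
     \Om_W:=\Om+d\inner{\mu}{\theta}+a\,\om_\bP
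     =\Om\oplus\bigl(\inner{\mu}{d\theta}+a\,\om_\bP\bigr)
$$
is symplectic and compatible with the direct sum $J$ of the two almost complex structures.
Here $\om_\bP$ is the product Fubini--Study form. Invariant functions on $Y$ descend to $W$.
Their Hamiltonian vector fields are vertical and agree with those on $Y$, and their
linearized flows are the identity on $T\bP$. In particular $T$ acts on $W$ with moment map
$\mu$, preserving $J$.

Let $b:\ft\to\R$ be a smooth nondecreasing function of $|m|$ that equals $|m|^2$ for
$|m|\le\eps$ and is constant for $|m|\ge2\eps$. Let $\rho_\bP$ represent $c_1(T\bP)$.
Define forms on $W$ by
$$
     \lambda:=\inner{\nabla b(\mu)}{\alpha-\theta},\qquad
     \rho_W:=\rho+d\inner{\nu}{\theta}+\rho_\bP.
$$
Then $\lambda$ is supported in $\{|\mu|\le2\eps\}$ and $\rho_W$ represents $c_1(TW)$.
The forms $d\lambda$ and $\rho_W$ have no mixed terms, and their vertical parts do not depend
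on $N$. We choose $a=a(N)$ so large that their horizontal parts have norm at most one.
Then {\it the norms of $d\mu$, $X_H$, $\lambda$, $d\lambda$, and $\rho_W$ are bounded
independently of $c$ and $N$.}

\subsection{The generators}

Put $F:=\frac c2|\mu|^2$, so that $X_F$ is the infinitesimal action of $c\mu$. Write
$\phi_0:=\id$ and $\phi_1:=\phi$. For $g\in T$ and $i\in\{0,1\}$ let $\Ce_g\subset\G$ be the
centralizer of $g$ and let
$$
     Z^i_g:=\{z\in Z\,|\,\phi_i(z)=gz\}.
$$
Only finitely many of these sets are nonempty. The set $Z^1_g$ consists of one $\Ce_g$-orbit
for each $[z,g']\in\Pp(H)$ with $g'$ conjugate to $g$.

\begin{lemma}\label{le:bott}
On $\{|\mu|<4\eps\}\subset W$ the Hamiltonian $F+iH$ is Morse--Bott for $i=0,1$. Its fixed
point set is the union of the manifolds
$$
     P^i_m:=\bigl(Z^i_g\times\{m\}\bigr)_N,\qquad g=\exp(-cm).
$$
\end{lemma}

\begin{proof}
It suffices to argue in $Y$. The flows of $F$ and $H$ commute. By
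Proposition~\ref{prop:model}~(ii) the fixed points are as stated, and near them the time-one
map is $(z,m)\mapsto(\exp(cm)\phi_i(z),m)$. Flatness implies that $d\phi$ preserves
$\ker\alpha$ there. In the splitting $\ker\alpha\oplus\g\oplus\ft$ the differential at a fixed
point is therefore
$$
     (v,\eta,\hat m)\mapsto(g^{-1}d\phi_i\,v,\;g^{-1}\eta g+c\hat m,\;\hat m).
$$
Since $\eta-g^{-1}\eta g$ is orthogonal to $\ft$, a fixed vector has $\hat m=0$ and
$\eta\in{\rm Lie}(\Ce_g)$. Moreover $gv=v$ if $i=0$, and $v=0$ if $i=1$ by nondegeneracy.
These are exactly the tangent vectors of $Z^i_g\times\{m\}$.
\end{proof}

Choose $\eps'\in(3\eps,4\eps)$ so that no $P^i_m$ meets $\{|\mu|=\eps'\}$. Choose generic
time dependent functions $f^i$ on $W$, supported in $\{|\mu|>\eps'\}$ and with
$|f^i|,|df^i|\le1$, so that all $1$-periodic orbits of
$$
     K^0:=F+f^0,\qquad K^1:=F+H+h+f^1
$$
in that region are nondegenerate. Then $K^0$ and $K^1$ are Morse--Bott and
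$K^0\le K^1\le K^0+2h$. Denote the continuation maps by
$$
     \Phi:\CF(K^0)\to\CF(K^1),\qquad\Psi:\CF(K^1)\to\CF(K^0).
$$
Call a component {\bf inner} if $|\mu|<\eps$ on it. For $0\le R<c\eps^2$ let
$L^i_R\subset\CF(K^i)$ be the sum of the modules $H^j(P;o_P)\otimes\Lambda$ with $P$ inner and
$$
     j\le\dim Y,\qquad c|\mu(P)|^2\le R.
$$
Let $\Pi^i_R$ be the projection onto $L^i_R$ along the other summands.

\begin{lemma}\label{le:cocycle}
For $|m|<\eps$ the orbits in $P^0_m$ are contractible and the local system on $P^0_m$ is
trivial. For $R<c\eps^2$ there is a $\Lambda$-linear map $\sigma_R:L^0_R\to\CF(K^0)$ with
$$
     d\sigma_R=0,\qquad\Pi^0_R\sigma_R=\id.
$$
\end{lemma}

\begin{proof}
Let $g:=\exp(-cm)$ and consider the affine function of the moment map
$$
     \ell:=c\inner{m}{\mu}-\frac c2|m|^2=F-\frac c2|\mu-m|^2.
$$
Its flow is a subgroup of $T$, so it is Morse--Bott with fixed point set $Q=(Y^g)_N$ and
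trivial local system. Each component of $Q$ is a closed Hamiltonian $T$-manifold and so contains
a fixed point of $T$. Hence all orbits in $Q$ are contractible. The components of a moment map
are perfect Morse--Bott functions~\cite{KIRWAN}, so
$\dim H^*(Q)=\dim H^*(W^T)=\dim H^*(W)$. By {\it (Rank)}, $d=0$ on $\CF(\ell)$.

On the support of $f^0$ we have $F-\ell\ge2c\eps^2>1$. Hence $\ell\le K^0$, with equality exactly
where $\mu=m$. By~(\ref{eq:weight}) the solutions of weight zero for $(\ell,K^0)$ are the orbits
in $Q\cap\mu^{-1}(m)=P^0_m$. By Lemma~\ref{le:onto} their linearized operators are onto.
So {\it (Leading term)} applies. The local system on $P^0_m$ is trivial, and each class in the
image of $H^*(Q)\to H^*(P^0_m)$ is congruent modulo $\fm$ to a cocycle of $\CF(K^0)$.
In degrees at most $2N$ this restriction is the map
$$
     H^*_T(Y^g)\to H^*_T(Y^g\cap\mu^{-1}(m)),
$$
which is onto by Kirwan's theorem~\cite{KIRWAN}. Choose such a cocycle for each element of a
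basis of $L^0_R$. This defines $\sigma:L^0_R\to\ker d$ with $\Pi^0_R\sigma\equiv\id$ modulo $\fm$.
Since $\Lambda$ is a local ring we may put $\sigma_R:=\sigma(\Pi^0_R\sigma)^{-1}$.
\end{proof}

For every $g\in T$ the number of $\xi\in\ft$ with $\exp(-\xi)=g$ and $|\xi|\le s$ is asymptotic
to $v_0s^r$ as $s\to\infty$, where $v_0>0$ is independent of $g$.

\begin{lemma}\label{le:count}
{\bf (i)} If $P$ is an inner component of $K^0$ or $K^1$ then $H^j(P;o_P)=0$ for
$\dim Y<j\le2N$.

\smallskip\noindent{\bf (ii)} As $cR\to\infty$ with $R<c\eps^2$ we have, uniformly in $N$,
\begin{align*}
     \rank L^0_R&=r!\,v_0(cR)^{r/2}\bigl(\dim H^*(IX)+o(1)\bigr),\\
     \rank L^1_R&\le r!\,v_0(cR)^{r/2}\bigl(\#\Pp_0(H)+o(1)\bigr).
\end{align*}
\end{lemma}

\begin{proof}
The group $\Ce_g$ is a product of unitary groups. Put $w_g:=\dim H^*(\Ce_g/T)$. The conjugacy
class of $g$ meets $T$ in $r!/w_g$ points.

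For $j\le2N$ we have $H^j(P^0_m)=H^j_T(Z^0_g)=H^j(Z^0_g/T)$, which proves~(i) for $K^0$.
By Leray--Hirsch, $\dim H^*_T(Z^0_g)=w_g\dim H^*(Z^0_g/\Ce_g)$. The space $IX$ is the disjoint
union of the spaces $Z^0_g/\Ce_g$, one for each conjugacy class. Hence
\begin{equation}\label{eq:sum}
     \sum_{g\in T}\dim H^*_T(Z^0_g)=r!\,\dim H^*(IX).
\end{equation}

An inner component of $K^1$ has the form $P=(\Ce_g/\Gamma)_N$ with $\Gamma$ finite. Its finite
cover $(\Ce_g)_N$ is an $\bS$-bundle over a flag manifold and so is simply connected. By transfer,
$H^j(P;o_P)$ injects into $H^j((\Ce_g)_N)$, which is isomorphic to $H^j(\Ce_g/T)$ for $j\le2N$.
This proves~(i) for $K^1$, and shows that $P$ contributes at most $w_g$ to the rank of $L^1_R$.
The orbits in $P$ are contractible in $W$, so the map $W\to X$ given by
Proposition~\ref{prop:model}~(i) shows that $P$ comes from an element of $\Pp_0(H)$. Each element
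of $\Pp_0(H)$ occurs for $r!/w_g$ values of $g\in T$. So the sum that corresponds
to~(\ref{eq:sum}) is at most $r!\,\#\Pp_0(H)$.

Finally, each $g$ occurs once for every $\xi=cm$ with $\exp(-\xi)=g$ and $|\xi|^2\le cR$.
This proves~(ii).
\end{proof}

\subsection{A priori estimates}

\begin{lemma}\label{le:slow}
There is a constant $\kappa\in(0,1]$, independent of $c$ and $N$, with the following property.
If a loop $x$ in $W$ meets $\{|\mu|\le2\eps\}$ and satisfies
$\|\dot x-X_{K^i}(x)\|_{L^2}\le\kappa$, then along $x$
$$
     \iota(X_{K^i}-X_F)d\lambda=0,\qquad\iota(X_{K^i})\rho_W=0.
$$
\end{lemma}

\begin{proof}
On $\{|\mu|\le3\eps\}$ we have $X_{K^i}=X_F+iX_H$ and $d\mu(X_{K^i})=0$. So $x$ stays in this set
if $\kappa\|d\mu\|_{L^\infty}<\eps$. There $\nu=0$ and hence $\iota(X_F)\rho_W=0$. This settles
the case $i=0$.

Let $i=1$. Write $x(t)=[y(t),e(t)]$ for $0\le t\le1$, where $e$ is a horizontal path in $\bS$, and put
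$$
     y_0(t):=\exp\Bigl(-c\int_0^t\mu(y(t'))\,dt'\Bigr)y(t).
$$
Since the metric and $H$ are invariant,
$$
     \|\dot y_0-X_H(y_0)\|_{L^2}\le\kappa,\qquad y_0(1)\in Ty_0(0),\qquad|\mu(y_0)|\le3\eps.
$$
These conditions on a path in $Y$ involve neither $c$ nor $N$. A sequence of such paths with
$\kappa\to0$ has a subsequence that converges uniformly to a trajectory of $X_H$, and the limit lies
over $\Theta$ by Proposition~\ref{prop:model}~(ii). So for small $\kappa$ the paths $y_0$ and $y$ lie
over $O$. There $\iota(X_H)d\lambda=0$, by~(\ref{eq:flat}) and because
$X_H\in\ker\alpha\cap\ker d\mu$, and $\iota(X_H)\rho_W=0$ by Proposition~\ref{prop:model}~(iii).
\end{proof}

\begin{proposition}\label{prop:local}
There is a constant $D>0$, independent of $c$ and $N$, such that the following holds. If $c$ is
sufficiently large, $R:=c\eps^2/2$, and $N$ is sufficiently large depending on $c$, then
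$R+D<c\eps^2$ and
$$
     \Pi^0_R\,d=\Pi^0_R\,d\,\Pi^0_{R+D},\qquad
     \Pi^0_R\Psi=\Pi^0_R\Psi\,\Pi^1_{R+D}.
$$
\end{proposition}

\begin{proof}
Suppose that $d$ or $\Psi$ has a nonzero entry from $H^j(P;o_P)$ to a summand $H^{j'}(P';o_{P'})$ of
$L^0_R$, and take a chain as in {\it (Support)}. We must show that $P$ is inner,
$c|\mu(P)|^2\le R+D$, and $j\le\dim Y$. Below, $C$ denotes constants independent of $c$, $N$, and the
chain.

For each cylinder $u$ of the chain put $e(s):=\|\p_su(s,\cdot)\|_{L^2}$. Let $I\subset\R$ be the set
where $e(s)>\kappa$, together with $[-1,1]$ in the case of the continuation cylinder. Summing over
the cylinders we have
\begin{equation}\label{eq:fast}
     \sum\int_\R e^2\le E,\qquad\sum\int_Ie\le\frac E\kappa+2.
\end{equation}
For $s\notin I$ we have $X_{K_s}=X_{K^i}$ with $i=0$ or $1$, and the loop $x=u(s,\cdot)$ satisfies
$\|\dot x-X_{K^i}(x)\|_{L^2}\le\kappa$. Define a function on the loop space of $W$ by
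$$
     \Ss(x):=\int_0^1\Bigl(\lambda\bigl(\dot x-X_F(x)\bigr)+c\,b(\mu(x))\Bigr)dt.
$$

\medskip\noindent{\bf Step~1.}
{\it There is a constant $D$, independent of $c$ and $N$, such that $\Ss\le R+D$ on all loops
$u(s,\cdot)$ of the chain and on their limits.}

\medskip\noindent
The function $k:=\lambda(X_F)-c\,b(\mu)=c\inner{\nabla b(\mu)}{\mu}-c\,b(\mu)$ satisfies
$$
     dk=c\inner{d(\nabla b(\mu))}{\mu}=-\iota(X_F)d\lambda,
$$
because $\lambda$ is $T$-invariant. Since $\Ss(x)=\int x^*\lambda-\int k(x)\,dt$, it follows that
\begin{align*}
     \frac d{ds}\Ss(u(s,\cdot))
     &=\int_0^1d\lambda(\p_su,\p_tu-X_F)\,dt\\
     &=\int_0^1\Bigl(d\lambda(\p_su,J\p_su)+d\lambda(\p_su,X_{K_s}-X_F)\Bigr)dt.
\end{align*}
The first term is bounded by $Ce(s)^2$ and the second by $Ce(s)$. For $s\notin I$ the second vanishes,
since either the loop misses the support of $\lambda$ or Lemma~\ref{le:slow} applies.
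By~(\ref{eq:fast}) the total variation of $\Ss$ along all cylinders is at most a constant $D$.

On every $1$-periodic orbit of $K^i$ we have $\Ss=c\,b(\mu)$. Indeed $\lambda(X_H)=0$, and the orbits in
$\{|\mu|>\eps'\}$ lie where $\lambda=0$ and $b$ is constant. So $\Ss$ is constant on each component.
As $\Ss\le R$ on $P'$, Step~1 follows.

\medskip\noindent{\bf Step~2.}
{\it If $c$ is large then all components met by the chain at the ends of its cylinders are inner,
$c|\mu(P)|^2\le R+D$, and $\iota(X_{K_s})\rho_W=0$ along $u(s,\cdot)$ for $s\notin I$.}

\medskip\noindent
If $x$ is a limit orbit, or $x=u(s,\cdot)$ with $s\notin I$, then $\|\dot x-X_F(x)\|_{L^2}\le C$.
By Step~1,
$$
     c\int_0^1b(\mu(x))\,dt\le R+D+C<c\eps^2
$$
for large $c$. So $x$ meets $\{|\mu|<\eps\}$ and Lemma~\ref{le:slow} applies. On an inner component
$\Ss=c|\mu|^2$. This proves Step~2.

\medskip\noindent{\bf Step~3.}
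{\it There is a constant $D'(c)$, independent of $N$, with $|j-j'|\le D'(c)$.}

\medskip\noindent
We have $\rho_W(\p_su,\p_tu)=\rho_W(\p_su,J\p_su)+\rho_W(\p_su,X_{K_s})$ and $|X_{K_s}|\le C(1+c)$.
The integral of $\rho_W$ over a holomorphic sphere is bounded by $C$ times its area. By Step~2
and~(\ref{eq:fast}), the integral of $\rho_W$ over the chain is bounded in absolute value by $C(1+c)$.

By Lemma~\ref{le:slow}, $\iota(\dot x)\rho_W=0$ for each orbit $x$ in an inner component. So $\rho_W$
vanishes on the cylinder swept out by a path in such a component, and
$$
     n(P):=\ind(x,v)-2\int v^*\rho_W
$$
depends only on the inner component $P$ that contains $x$. The orbit $x$ lies in a fibre $Y$ of
$W\to\bP$. A fixed point of $T$ gives a section of this bundle, so $x$ is contractible in the fibre and
we may choose $v$ there. The linearized flow is trivial on $T\bP$. Hence $n(P)$ equals the corresponding
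number for the orbit $x$ of $F+iH$ in $Y$, formed with $\rho$. For given $c$ there are finitely many such
numbers, and they do not depend on $N$. By {\it (Support)},
$$
     |j-j'|\le1+|n(P)-n(P')|+2C(1+c).
$$
This proves Step~3.

\medskip\noindent
Now choose $N$ with $2N\ge\dim Y+D'(c)$. Then $j\le2N$, and Lemma~\ref{le:count}~(i) gives $j\le\dim Y$.
\end{proof}

\subsection{Comparison of ranks}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c$, $R$, and $N$ be as in Proposition~\ref{prop:local}. For $y\in\CF(K^0)$ the cocycle
$z:=\sigma_{R+D}\Pi^0_{R+D}y$ satisfies $\Pi^0_{R+D}z=\Pi^0_{R+D}y$. By the proposition,
$\Pi^0_Rdy=\Pi^0_Rdz=0$. Thus $\Pi^0_R$ vanishes on coboundaries. By {\it (Composition)}, the map
$(\Psi\Phi-q^{2h})\sigma_R$ takes values in the coboundaries. Using the proposition again we obtain
$$
     (\Pi^0_R\Psi)\,(\Pi^1_{R+D}\Phi\sigma_R)=\Pi^0_R\Psi\Phi\sigma_R=q^{2h}\,\id.
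$$
So multiplication by $q^{2h}$ on $L^0_R$ factors through $L^1_{R+D}$. Lift the two factors to matrices over
$\Lambda_0$. Since $E=2h+1$ their product has the form $q^{2h}(\id+qA)$, which is invertible over the field
of fractions. Hence
$$
     \rank L^0_R\le\rank L^1_{R+D}.
$$
Let $c\to\infty$. Then $(R+D)/R\to1$, and Lemma~\ref{le:count}~(ii) gives
$\dim H^*(IX)\le\#\Pp_0(H)$.
\end{proof}

\begin{remark}\rm
The two notions of contractibility in Theorems~A and~B differ, and Theorem~B fails with the first one. If
$\G=\Z/2$ acts on a point there are two relative periodic orbits and $I\bar M$ has two points, but only the
orbit with $g_0=1$ is contractible. We make no claim about coefficients of positive characteristic.
\end{remark}


\section{Examples with eight fixed points}\label{sec:example}

We perturb a Hamiltonian map of finite order by an invariant function. A Hamiltonian involution was used
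in~\cite{OAI} to go below the stable Morse number of a manifold. What allows us to go below the rational
Betti numbers is that the fixed point set in an orbifold can have several branches through the singular locus.

\begin{lemma}\label{le:AB}
There are smooth functions $e,A,B:\R/\Z\to\R$ with the following properties. The function $e$ is Morse with
four critical points $s_1,\dots,s_4$, and $A^2+B^2>0$. The only critical points of $e-A^2$ are $s_1,s_2$, and
$A=0$ near them. The only critical points of $e+B^2$ are $s_3,s_4$, and $B=0$ near them.
\end{lemma}

\begin{proof}
Let $s_1,\dots,s_4$ be in cyclic order, with critical values $1,-2,2,-1$. Enlarge $[s_1,s_2]$ and $[s_3,s_4]$
slightly to disjoint closed arcs $I_-$ and $I_+$. The complement of $I_-$ is an arc $(s',s'')$ such that
$e>e(s')$ on $(s',s'']$ and $e$ has positive derivative at both ends. So on $(s',s'')$ there is a function
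$e_-<e$ with positive derivative such that $e-e_-=\exp(-1/{\rm dist}(\cdot,I_-))$ near the ends. Put
$A:=\sqrt{e-e_-}$ there and $A:=0$ on $I_-$. On the complement of $I_+$ the function $e$ is smaller than its value
at the final endpoint, and $B$ is obtained in the same way from an increasing function $e_+>e$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Use coordinates $(w,z,s,y)\in\C\times\C^k\times\T^2$. The level set is $k|w|^2+|z|^2={\rm const}>0$. The quotient
is the product of $\T^2$ with a weighted projective space of complex dimension $k$, and $I\bar M$ is the disjoint
union of $\bar M$ and $k-1$ copies of $\{z=0\}\cong\T^2$. This gives the two dimensions.

Let $\zeta:=e^{2\pi i/k}$ and
$$
     \psi(w,z,s,y):=(w,\zeta z_1,\zeta^2z_2,\dots,\zeta^kz_k,s,y).
$$
This is the time-one map of an invariant quadratic Hamiltonian, and $\psi^k=\id$. Its fixed point set in $\bar M$
is the union of the $k$ suborbifolds $\bar M_j:=\{z_l=0\mbox{ for }l\ne j\}$. Near the level set define
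$$
     u:=\frac{|z|^{2k}-|w|^2}{|z|^{2k}+|w|^2},\qquad
     v:=\frac{2\,{\rm Re}\bigl(\bar w(z_1^k+\dots+z_k^k)\bigr)}{|z|^{2k}+|w|^2},
$$
and, with $e,A,B$ evaluated at $s$ and $\delta\ge0$,
$$
     f_\delta:=e+(B^2-A^2)\Bigl(\frac{1+u}2+\delta|z|^2\Bigr)+ABv+\cos2\pi y.
$$
This function is invariant under $S^1$ and $\psi$. Extend it to $M$ with a cutoff function of the moment map.

\medskip\noindent{\bf Step~1.}
{\it For small $\delta\ge0$ the critical points of $f_\delta$ on $\bar M_j$ are the eight points with $z=0$,
$s\in\{s_1,\dots,s_4\}$, and $y\in\{0,1/2\}$.}

\medskip\noindent
By symmetry the derivatives in $z$ vanish along $\{z=0\}$, where $f_\delta=e+\cos2\pi y$. So these are the critical
points with $z=0$. The map $\bar M_j\to S^2\times\T^2$ given by $[w:z_j^k]$ is a local diffeomorphism for $z\ne0$.
Under it $u$ and $v$ become two of the coordinates of the unit sphere, and $z=0$ corresponds to $u=-1$. For fixed
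$(s,y)$ the function $f_0-\cos2\pi y$ is affine on $S^2$, with linear part of norm $(A^2+B^2)/2$. So it has two
critical points, which depend smoothly on $s$: a minimum with value $e-A^2$ and a maximum with value $e+B^2$.
The minimum is critical in $s$ only for $s=s_1,s_2$, where $A=0$, and the maximum only for $s=s_3,s_4$, where $B=0$.
In each case the point in question is $u=-1$. This proves Step~1 for $\delta=0$.

For small $\delta>0$ all critical points are close to the eight points. Near these, in the orbifold chart $w>0$ of
$\bar M$, we have
\begin{equation}\label{eq:normal}
     f_\delta=e(s)+\cos2\pi y+(B^2-A^2)\chi(|z|^2),\qquad\chi(0)=0,\quad\chi'>0,
\end{equation}
and $B^2\ne A^2$. So there are no critical points with $z\ne0$.

\medskip\noindent{\bf Step~2.}
{\it Fix a small $\delta>0$ and let $\varphi^t$ be the flow of $f_\delta$. For small $t>0$ the map
$\phi:=\psi\circ\varphi^t$ has the required properties.}

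\medskip\noindent
It is the time-one map of an invariant periodic Hamiltonian. Since $\psi$ and $\varphi^t$ commute, a fixed point of
$\phi$ in $\bar M$ is fixed by $\phi^k=\varphi^{kt}$, and its lift to an orbifold chart is fixed by $\varphi^{k^2t}$.
A Lipschitz vector field has no nonconstant orbits of small period~\cite{YORKE}. So for small $t$ the fixed points of
$\phi$ are the critical points of $f_\delta$ that are fixed by $\psi$. By Step~1 these are the eight points.

Each of them has the abelian isotropy group $\Z/k$ and gives $k$ inequivalent relative periodic orbits.
By~(\ref{eq:normal}), $d\varphi^t$ multiplies $z$ by $e^{i\vartheta}$ with $\vartheta$ small and nonzero, and acts on
$(s,y)$ by the short time flow of a nondegenerate quadratic form. The isotropy group and $\psi$ multiply the $z_j$ by
$k$th roots of unity. Hence all $8k$ orbits are nondegenerate.
\end{proof}


\appendix

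\section{Flat connections near a set of dimension one}

\begin{lemma}\label{le:flat}
Let $\G$ act locally freely on a closed manifold $Z$ and let $\Theta\subset X=Z/\G$ be a compact set of covering
dimension at most one. Then $Z$ carries a connection that is flat over a neighbourhood of $\Theta$.
\end{lemma}

\begin{proof}
Call an open set $D\subset X$ a tube if $\pi^{-1}(D)\cong\G\times_\Gamma B$, where $B$ is a ball in a representation
of a finite group $\Gamma$. Over a tube there is a flat connection, with leaves the images of $\{g\}\times B$. Moreover,
for any two flat connections over $D$ there is a flat connection on $[0,1]\times\pi^{-1}(D)$ that agrees with their
pullbacks near the two ends. To see this, pull back each of them under $(s,[g,v])\mapsto[g,\chi(s)v]$ with a cutoff
function $\chi$. Where $\chi=0$ the two pullbacks agree, because an orbit carries only one connection, and so they can
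be joined.

Cover $X$ by finitely many tubes, and choose $\delta>0$ so that every set of diameter at most $3\delta$ lies in one of
them. Cover $\Theta$ by finitely many open sets $O_i\subset X$ without triple intersections, such that each $O_i$ lies in
a tube $D_i$ of diameter less than $\delta$. Choose a flat connection $\alpha_i$ over the $\delta$-neighbourhood of $O_i$.
If $i<j$ and $O_i\cap O_j\ne\emptyset$ then $\alpha_i$ and $\alpha_j$ are both defined over $D_i$. Let $\alpha_{ij}$ be a
flat connection on $[0,1]\times\pi^{-1}(D_i)$ from $\alpha_i$ to $\alpha_j$. Choose a smooth partition of unity $\chi_i$ on
$\bigcup O_i$ subordinate to the $O_i$. Over $O_i\cap O_j$ take the pullback of $\alpha_{ij}$ under
$z\mapsto(\chi_j(\pi(z)),z)$, and over points that lie only in $O_i$ take $\alpha_i$. This is a smooth flat connection over
$\bigcup O_i$. After shrinking its domain it extends to a connection on $Z$.
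\end{proof}


\section{The solutions of weight zero}

\begin{lemma}\label{le:onto}
Let $\ell$ and $Q$ be as in the proof of Lemma~\ref{le:cocycle}. For the pair $(\ell,K^0)$ the linearization
of~(\ref{eq:floer}) at an orbit in $P^0_m$, with the limits free to move in $Q$ and $P^0_m$, is onto.
\end{lemma}

\begin{proof}
The orbit has the form $\exp(tcm)x$. Let $V:=T_xW$ and $g:=\exp(-cm)$. Since $J$ is $T$-invariant, the substitution
$u=\exp(tcm)u'$ turns the linearized operator into
$$
     \p_s+A(s),\qquad A(s):=J\p_t-\beta(s)S,\qquad S:=c\,d\mu(x)^*d\mu(x)\ge0,
$$
acting on functions $v:\R^2\to V$ with $v(s,t+1)=gv(s,t)$. The operator $S$ commutes with $g$ and has image in $V^g=T_xQ$.
Moreover $SJS=0$, because the components of $\mu$ Poisson commute. The self-adjoint operators $A(s)$ preserve the space $V^g$
of functions constant in $t$, and hence its $L^2$-orthogonal complement. We treat the two summands separately.

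If $A(s)v=0$ then $v(t)=v_0-t\beta(s)JSv_0$, and so $(g-\id)v_0=-\beta(s)JSv_0$. The right hand side lies in $V^g$ and the
left hand side is orthogonal to $V^g$. So both vanish and $v$ is constant. Thus on the complement every $A(s)$ is invertible,
and $\p_s+A(s)$ is Fredholm of index zero. An element $v$ of its kernel satisfies
$$
     \frac d{ds}\inner{Av}{v}_{L^2}=-2\|\p_sv\|^2_{L^2}-\beta'(s)\inner{Sv}{v}_{L^2}\le0.
$$
Since $v$ decays at both ends, $\p_sv=0$ and hence $v=0$. So the operator is bijective on the complement.

On $V^g$ the operator is $v\mapsto\dot v-\beta Sv$, where $v$ converges exponentially to a vector in $V^g$ as $s\to-\infty$ and
to a vector in $V^g\cap\ker S=T_xP^0_m$ as $s\to+\infty$. Given an exponentially decaying function $f$, a preimage is
$$
     v(s)=-\int_s^\infty\exp\Bigl(-S\int_s^{s'}\beta\Bigr)f(s')\,ds'.
$$
This proves the lemma.
\end{proof}


\end{document}
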